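\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bfeta}{\boldsymbol{\eta}}
\newcommand{\bom}{\boldsymbol{\omega}}
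\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Leray's flux problem for the steady Navier--Stokes equations:
arbitrary plane domains, an explicit estimate, and spatial flows with slip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the nonhomogeneous boundary value problem for the steady
Navier--Stokes equations is solvable in every bounded plane domain. Nothing is
assumed about the regularity of the boundary, the number of its components, or
the size and sign of the fluxes. For finitely connected domains we obtain an
explicit a priori estimate, exponential in the fluxes and polynomial in the other
data. In three dimensions we prove solvability for arbitrary fluxes, without
symmetry, under Navier's slip condition with sufficiently large friction. The
general three-dimensional no-slip problem is not settled here.
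\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded domain in $\R^2$ or $\R^3$. A steady flow in $\Omega$
with viscosity $\nu>0$ and prescribed boundary velocity is described by
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
-\nu\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p&=&\bff&\text{in }\Omega,\\[2pt]
\dv\bu&=&0&\text{in }\Omega,\\[2pt]
\bu&=&\ba&\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
If $\partial\Omega$ is Lipschitz, with components $\Gamma_1,\dots,\Gamma_N$ and
outward normal $\bn$, a solution can exist only when
\begin{equation}\label{flux}
\F_1+\dots+\F_N=0,\qquad \F_j=\int_{\Gamma_j}\ba\cdot\bn\,dS .
\end{equation}
Leray's problem asks whether \eqref{flux} is also sufficient.

J.~Leray \cite{Leray} proved existence when every $\F_j$ vanishes. In that case
the cut-off construction of E.~Hopf \cite{Hopf} gives an effective estimate of
the solution, which in general grows exponentially with $1/\nu$. The construction
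does not extend to arbitrary fluxes \cite{Takeshita}. Small fluxes can be admitted
(see \cite{Galdi}), and so can large ones in plane problems with a reflection
symmetry. The latter result is due to Ch.~Amick \cite{Amick}, and H.~Fujita
\cite{Fujita} found an effective estimate for it.

The first theorem for large fluxes without symmetry was proved by M.~Korobkov,
K.~Pileckas and R.~Russo \cite{KPR1}. It concerns a doubly connected plane
Lipschitz domain, with $\ba\in W^{1/2,2}(\partial\Omega)$, $\bff=0$, and
nonnegative flux through the inner boundary. In \cite{KPR2} the same authors
removed the sign condition and treated all plane and axially symmetric domains of
class $C^2$, with $\ba\in W^{3/2,2}(\partial\Omega)$ and $\bff\in W^{1,2}(\Omega)$.
The monograph \cite{KPRbook} allows $\bff\in L^2(\Omega)$. Recently Z.~Zhang
\cite{Zhang} extended these theorems to domains with finitely many Lipschitz
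boundary components, $\ba\in W^{1/2,2}(\partial\Omega)$, and forces in the dual of
the energy space. To our knowledge this is the most general result so far. All
these proofs argue by contradiction, and they give no effective bound for the
solution.

The corresponding question for Navier's slip condition was studied by G.~P.~Galdi
and T.~Yamamoto \cite{GY}. They proved solvability for arbitrary fluxes in plane
domains when the friction coefficient is at least $2\nu$ times the curvature of the
boundary. They also explain that their argument does not apply directly in three
dimensions, even when all the fluxes vanish.

In this paper we prove three results. First, \eqref{NS} is solvable in
\emph{every} bounded plane domain, possibly infinitely connected and with no
regularity of the boundary (Theorem~\ref{T1}). This contains the existence
theorems of \cite{KPR1} and the plane cases of \cite{KPR2,KPRbook,Zhang}. Second,
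in finitely connected plane domains all solutions obey an explicit estimate
(Theorem~\ref{T2}). For a Lipschitz domain it reads
\begin{equation}\label{explicit}
\|\nabla\bu\|_{L^2(\Omega)}\le c_\Omega
\Big(1+\frac{\|\ba\|_{W^{1/2,2}(\partial\Omega)}}{\nu}\Big)^{C}
\exp\Big(\frac{c_\Omega}{\nu}\sum_{j=1}^N|\F_j|\Big)
\Big(\nu+\frac{\|\bff\|_*}{\nu}\Big),
\end{equation}
where $C$ is an absolute constant and $\|\cdot\|_*$ is the norm dual to the energy
norm. For zero fluxes, \eqref{explicit} replaces Hopf's exponential bound by a
polynomial one. Third, the theorem of Galdi and Yamamoto holds in every smooth
bounded domain of $\R^3$, for arbitrary fluxes and without symmetry
(Theorem~\ref{T3}). The slip length may be arbitrarily small, but we cannot let it
tend to zero. Thus Leray's problem with the no-slip condition in a general
three-dimensional domain remains open.

The proofs rest on a weighted energy identity. If
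$\bfeta=\varphi\bu+\nu\nabla\varphi$, then
\begin{equation}\label{identity}
\nu\curl\bu\cdot\curl\bfeta+(\curl\bu\times\bu)\cdot\bfeta
=\nu\varphi\,|\curl\bu|^2 .
\end{equation}
With slip, there is a positive $\varphi$ for which $\bfeta$ is an admissible test
field. With the no-slip condition in the plane, we construct instead a weight that
is constant on streamlines and gives the same cancellation up to a small error.

Several ideas come from earlier work. The comparison of a large solution with an
Euler flow goes back to \cite{Leray}, and the use of the Sobolev Morse--Sard
theorem in this problem to \cite{KPR1}. Averaging over closed streamlines is
familiar from \cite{Batchelor,FW}. Identity \eqref{identity} amounts to testing
the equation for the total head pressure with a solution of the adjoint equation.
This device was used for other purposes by J.~Frehse and M.~R\r{u}\v{z}i\v{c}ka
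\cite{FR} and, with a positive weight, by B.~Pineau and V.~Vicol \cite{PV}.

\section{Notation and preliminary results}

In Sections 2--4, $\Omega\subset\R^2$ is an arbitrary bounded domain and
$\Omega^c=\R^2\setminus\Omega$. After a dilation we may assume that
$\overline\Omega$ lies in the unit disc $B$. We write $\|\cdot\|_q$ for the norm of
$L^q(B)$, and integrals with no indicated domain are taken over $B$. Lebesgue
measure in any dimension is denoted by $|\cdot|$, and one-dimensional Hausdorff
measure by $\mathfrak H^1$. In these sections $C,c,c_0,c_1,c_2$ are positive
absolute constants.

Let $J_0^\infty(\Omega)$ be the set of divergence free fields in
$C_0^\infty(\Omega)$, and let $H(\Omega)$ be its closure in the norm
$\|\bv\|_H=\|\nabla\bv\|_2$. The dual norm is $\|\cdot\|_*$. Elements of
$H(\Omega)$ are extended by zero. Each $\bv\in H(\Omega)$ has a unique continuous
stream function $\psi\in W^{2,2}(\R^2)$ that vanishes outside $B$:
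\[
\bv=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi),\qquad
\omega=\curl\bv=\Delta\psi,\qquad \|\omega\|_2=\|\bv\|_H .
\]
We shall use the identity
\begin{equation}\label{lamb}
(\bv\cdot\nabla)\bv=\tfrac12\nabla|\bv|^2-\omega\nabla\psi .
\end{equation}
If $\|\bv\|_H=1$, the imbedding theorems give
\begin{equation}\label{imb}
\|\bv\|_4+\|\omega\nabla\psi\|_{4/3}\le C,\qquad
|\psi(x)-\psi(y)|\le C|x-y|^{1/2}.
\end{equation}
For $\bA\in L^4(B)$ we put
\[
[\bA]=\sup\Big\{\int\bA\cdot\nabla\phi\,dx:\ \phi\in C_0^\infty(B),\
\|\nabla\phi\|_{4/3}\le1\Big\}.
\]
Then $[\bA]\le\|\bA\|_4$, and $[\bA]\le C\|\dv\bA\|_2$ for $\bA\in W^{1,2}(B)$.

\begin{lemma}\label{L1}
Let $\partial\Omega$ be Lipschitz and let $\ba\in W^{1/2,2}(\partial\Omega)$ satisfy
\eqref{flux}. Then $\ba$ is the trace of a field $\bA\in W^{1,2}(B)$ such that
$\dv\bA=0$ in $\Omega$ and
\[
\|\bA\|_{W^{1,2}(B)}\le c_\Omega\|\ba\|_{W^{1/2,2}(\partial\Omega)},\qquad
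\|\dv\bA\|_2\le c_\Omega\sum_j|\F_j| .
\]
\end{lemma}

\begin{proof}
Extend $\ba$ to a field in $W^{1,2}_0(B)$. In $\Omega$, and in each component of
$B\setminus\overline\Omega$, add a field with zero trace that makes the divergence
constant \cite[Section III.3]{Galdi}. The constant is $0$ in $\Omega$, and it is
$-\F_j/|D|$ in the component $D$ adjacent to $\Gamma_j$.
\end{proof}

\begin{lemma}\label{L2}
If $\bv\in J_0^\infty(\Omega)$, $\|\bv\|_H=1$, and $T\subset\R$ is a Borel set, then
$\int_{\{\psi\in T\}}|\bv|^2dx\le C|T|$.
\end{lemma}

\begin{proof}
Let $G(t)=\int_0^t\mathbf 1_T\,ds$. The integral equals
$\int\nabla G(\psi)\cdot\nabla\psi\,dx=-\int G(\psi)\,\omega\,dx$, and $|G|\le|T|$.
\end{proof}

\begin{lemma}\label{L3}
For $\rho\in L^2(B)$ put $\rho^\#(x)=\big(\int\rho(y)^2|x-y|^{-1/2}dy\big)^{1/2}$.
Then $\|\rho^\#\|_4\le C\|\rho\|_2$, and for every measurable $E\subset B$
\[
\int_E\frac{|\rho(y)|}{|x-y|}\,dy\le C|E|^{1/8}\rho^\#(x).
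\]
\end{lemma}

\begin{proof}
The first bound is Young's inequality, since $|x|^{-1/2}\in L^2_{\rm loc}(\R^2)$.
The second follows from Cauchy's inequality and
$\int_E|x-y|^{-3/2}dy\le C|E|^{1/4}$.
\end{proof}

The next lemma combines the Morse--Sard theorem and the Luzin $N$-property of
J.~Bourgain, M.~Korobkov and J.~Kristensen \cite{BKK}; see also
\cite[Section 2]{KPR2}. It is not needed for finitely connected domains.

\begin{lemma}\label{L4}
Let $\psi\in W^{2,1}(\R^2)$ be continuous with compact support, and let
$E\subset\R^2$. Suppose that for $\mathfrak H^1$-almost every $x\in E$ the mean of
$\nabla\psi$ over the disc of centre $x$ and radius $r$ tends to zero as $r\to0$.
Then $|\psi(E)|=0$.
\end{lemma}

The geometry of $\Omega$ will enter only through the function
\[
\fm(\delta)=\sup\big|\{t\in\R:\ \dist(t,\psi(\Omega^c))\le\delta\}\big|,
\]
where the supremum is over the stream functions of all $\bv\in J_0^\infty(\Omega)$
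with $\|\bv\|_H=1$.

\begin{lemma}\label{L5}
For every bounded domain, $\fm(\delta)\to0$ as $\delta\to0$. If $\Omega^c$ has
$N<\infty$ components, then $\fm(\delta)\le2N\delta$.
\end{lemma}

\begin{proof}
The stream function of a field in $J_0^\infty(\Omega)$ is locally constant near
$\Omega^c$. Hence it is constant on each component of $\Omega^c$, which gives the
second assertion.

If the first is false, there are $\alpha>0$, $\delta_k\to0$ and normalized fields
$\bv_k$ such that the $\delta_k$-neighbourhood of $\psi_k(\Omega^c)$ has measure at
least $\alpha$. Along a subsequence, $\bv_k\rightharpoonup\bv$ in $H(\Omega)$ and
$\psi_k\to\psi$ uniformly. Since $\bv\in W_0^{1,2}(\Omega)$, its means over
shrinking discs tend to zero at all points of $\Omega^c$ outside a set of zero
capacity \cite[Theorems 6.2.1 and 9.1.3]{AH}. Such a set is $\mathfrak H^1$-null.
By Lemma~\ref{L4} the compact set $\psi(\Omega^c)$ has measure zero, so for some
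$r>0$ its $r$-neighbourhood has measure less than $\alpha$. For large $k$ this
neighbourhood contains the $\delta_k$-neighbourhood of $\psi_k(\Omega^c)$, a
contradiction.
\end{proof}

\section{Approximate solutions of the Euler equation}

A field $\bv\in H(\Omega)$ solves the steady Euler equation exactly when
$\|(\bv\cdot\nabla)\bv\|_*=0$. In that case the vorticity is, formally, constant on
streamlines. Suppose that $h$ is also constant on streamlines and that $\nabla h$
has the same flux through each of them as a given field $\bA$. Then
$\int e^{-h}\omega\nabla\psi\cdot(\bA-\nabla h)\,dx$ should vanish. We prove a
quantitative form of this statement for approximate solutions.

\begin{lemma}\label{L6}
There is an absolute constant $c_0$ with the following property. Let
$\bv\in J_0^\infty(\Omega)$, $\|\bv\|_H=1$, and
$\varepsilon=\|(\bv\cdot\nabla)\bv\|_*$. Let $\bA\in W^{1,2}(B)$ and
\[
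M\ge1+\|\bA\|_{W^{1,2}(B)},\qquad L\ge c_0[\bA],\qquad 0<\sigma\le\tfrac18 .
\]
Then there is $h\in C_0^\infty(B)$ such that
\begin{equation}\label{hprop}
\bv\cdot\nabla h=0,\qquad |h|\le L,\qquad |\nabla h|\le CM\sigma^{-1}|\bv|,
\end{equation}
\begin{equation}\label{key}
\Big|\int e^{-h}\,\omega\nabla\psi\cdot(\bA-\nabla h)\,dx\Big|
\le Ce^LM^2\big(\sigma^{1/8}+\fm(\sigma^{19})^{1/4}+\varepsilon\sigma^{-121}\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta=\sigma^{19}$ and $\bX=\omega\nabla\psi$. If $\zeta\in W^{2,2}$ has
compact support in $\Omega$, then $\nabla^\perp\zeta\in H(\Omega)$, and
\eqref{lamb} gives
\begin{equation}\label{euler}
\Big|\int\bX\cdot\nabla^\perp\zeta\,dx\Big|\le\varepsilon\|\Delta\zeta\|_2 .
\end{equation}

\smallskip
1. \emph{Stream tubes.} By Sard's theorem and the coarea formula we can choose
$t_0$ so that all the numbers $t_j=t_0+j\delta$, $j\in\mathbb Z$, are regular values
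of $\psi$ and
\begin{equation}\label{length}
\sum_j\mathfrak H^1(\{\psi=t_j\})\le\delta^{-1}\|\bv\|_1\le C\delta^{-1}.
\end{equation}
As $0$ is a critical value, these level sets consist of finitely many smooth
Jordan curves.

By a \emph{tube} we mean a component $S$ of a set $\{t_j<\psi<t_{j+1}\}$ for which
$[t_j,t_{j+1}]$ does not meet $\psi(\Omega^c)$. There are finitely many tubes, and
their closures are compact subsets of $\Omega$. The boundary of a tube $S$ consists
of an outer curve and possibly some inner curves. Let $\widehat S\subset B$ be the
open region enclosed by the outer curve. The regions enclosed by the inner curves
are the \emph{holes} of $S$. Let $U_S$ be a hole of largest area ($U_S=\emptyset$ if
there is none), and put $E_S=\widehat S\setminus U_S$.

For two different tubes, either $\widehat S\cap\widehat S'=\emptyset$, or one of
$\widehat S$, $\widehat S'$ lies in a hole of the other tube. Consequently the sets
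$(\widehat S\times\widehat S)\setminus\bigcup_U(U\times U)$, where $U$ runs over the
holes of $S$, are pairwise disjoint in $B\times B$. The measure of such a set is at
least $|\widehat S|^2-|U_S||\widehat S|\ge|E_S|^2$. Hence
\begin{equation}\label{pairs}
\sum_S|E_S|^2\le\pi^2 .
\end{equation}

Let $d(t)$ be the distance from $t$ to the set $\{t_j\}$. Fix a smooth
$\delta$-periodic function $g$ with $0\le g\le1$ such that
\[
g=0\ \text{ if }d\le\sigma\delta,\qquad g=1\ \text{ if }d\ge2\sigma\delta,\qquad
|g^{(k)}|\le C(\sigma\delta)^{-k}\quad(k=1,2).
\]
Its integral $\delta_*$ over a period lies in $[\delta/2,\delta]$. For each tube
define $h_S\in C_0^\infty(\widehat S)$ by
\[
\nabla h_S=\mathbf 1_S\,g(\psi)\nabla\psi .
\]
On $S$ this function equals $\int_t^{\psi}g\,ds$, where $t$ is the value of $\psi$
on the outer curve. On each hole it equals $0$ or $\pm\delta_*$. Thus
$|h_S|\le\delta_*$. Put
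\[
e_S=\int\nabla h_S\cdot\nabla\psi\,dx=\int_Sg(\psi)|\bv|^2dx,\qquad
a_S=\int\nabla h_S\cdot\bA\,dx .
\]
Integration by parts gives
\begin{equation}\label{ea}
e_S=-\int h_S\,\omega\,dx\le C\delta,\qquad |a_S|\le CM\delta .
\end{equation}

\smallskip
2. \emph{Selection of tubes.} Call a tube \emph{small} if $|\widehat S|\le\sigma$,
and \emph{active} if
\[
|\widehat S|>\sigma,\qquad |E_S|\le\sigma^9,\qquad e_S>\sigma\delta .
\]
Let $\mathcal G$ be the family of all small and all active tubes.

By \eqref{length} and the isoperimetric inequality, at most
$C\delta^{-1}\sigma^{-1/2}$ tubes are not small. Those of them with
$e_S\le\sigma\delta$ contribute at most $C\sigma^{1/2}$ to $\sum e_S$. By
\eqref{pairs}, at most $C\sigma^{-18}$ tubes have $|E_S|>\sigma^9$, and by
\eqref{ea} they contribute at most $C\sigma$. Therefore
$\sum_{S\notin\mathcal G}e_S\le C\sigma^{1/2}$.

Let $\gamma=1-\sum_{S\in\mathcal G}\mathbf 1_S\,g(\psi)$. The intervals
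$[t_j,t_{j+1}]$ that meet $\psi(\Omega^c)$ have total length at most $\fm(\delta)$.
The part of the range of $\psi$ on which $g<1$ has measure at most $C\sigma$. So
Lemma~\ref{L2} gives $\int\gamma|\bv|^2dx\le C(\fm(\delta)+\sigma^{1/2})$. By
H\"older's inequality,
\begin{equation}\label{rest}
\int\gamma|\bX||\bA|\,dx\le
\|\omega\|_2\Big(\int\gamma|\bv|^2dx\Big)^{1/4}\|\bv\|_4^{1/2}\|\bA\|_8
\le CM\big(\fm(\delta)^{1/4}+\sigma^{1/8}\big).
\end{equation}

Let $S$ be active. If $h_S$ vanished on $U_S$, then \eqref{ea} would give
$e_S\le\delta|E_S|^{1/2}<\sigma\delta$. Hence
\begin{equation}\label{hole}
|h_S|=\delta_*\ \text{ on }U_S,\qquad |U_S|\ge\tfrac12|\widehat S|\ge\tfrac12\sigma .
\end{equation}
The Sobolev inequality $\|h_S\|_2\le C\|\nabla h_S\|_1\le C(|S|e_S)^{1/2}$ now
yields
\begin{equation}\label{iso}
\delta^2|\widehat S|\le C|S|\,e_S .
\end{equation}

\smallskip
3. \emph{The function $h$.} Put $\theta_S=a_S/e_S$ for active tubes, $\theta_S=0$
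for small tubes, and
\[
h=\sum_{S\in\mathcal G}\theta_Sh_S .
\]
By \eqref{ea}, $|\theta_S|\le CM/\sigma$. The tubes are disjoint, so the first and
third relations in \eqref{hprop} hold.

To bound $h(y)$, list the active tubes with $y\in\widehat S$ as $S_1,\dots,S_k$,
where $\widehat S_i$ lies in a hole of $S_{i+1}$. Then
$|S_i|\le|\widehat S_i|-|\widehat S_{i-1}|$, with $\widehat S_0=\emptyset$. We have
\[
|h(y)|\le\delta\sum_i|\theta_{S_i}|=\int\bA\cdot\nabla\phi\,dx,\qquad
\phi=\sum_i\frac{\delta\,\operatorname{sign}a_{S_i}}{e_{S_i}}\,h_{S_i}.
\]
Since $\int|\nabla h_S|^{4/3}dx\le|S|^{1/3}e_S^{2/3}$, inequality \eqref{iso} gives
\[
\int|\nabla\phi|^{4/3}dx\le\sum_i\Big(\frac{\delta^2}{e_{S_i}}\Big)^{2/3}|S_i|^{1/3}
\le C\sum_i\frac{|S_i|}{|\widehat S_i|^{2/3}}\le C\int_0^\pi s^{-2/3}ds .
\]
Thus $|h|\le c_0[\bA]$ with an absolute constant $c_0$, and \eqref{hprop} is proved.

Write $\varphi=e^{-h}$ and $\bY_S=\bA-\theta_S\nabla\psi$. The integral in
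\eqref{key} equals
\[
\int\gamma\varphi\,\bX\cdot\bA\,dx
+\sum_{S\in\mathcal G}\int_S\varphi\,g(\psi)\,\bX\cdot\bY_S\,dx .
\]
The first term is estimated by \eqref{rest}. On $S$ the function $h-\theta_Sh_S$ is
constant. So $\varphi$ differs from its value $\varphi_S$ at a fixed point of $S$ by
at most $Ce^LM\delta/\sigma$. Replacing $\varphi$ by $\varphi_S$ in the sum
therefore causes an error of at most $Ce^LM^2\delta/\sigma^2$. It remains to estimate
\begin{equation}\label{sum}
I=\sum_{S\in\mathcal G}\varphi_S\int_Sg(\psi)\,\bX\cdot\bY_S\,dx .
\end{equation}

\smallskip
4. \emph{On each tube, $\bY_S$ is close to a curl.} Fix $S\in\mathcal G$ and let
$\rho=\dv\bY_S=\dv\bA-\theta_S\omega$, so that $\|\rho\|_2\le CM/\sigma$. Put
\[
\rho'=\rho\mathbf 1_{\widehat S}\ \text{ if $S$ is small},\qquad
\rho'=\rho\mathbf 1_{E_S}+\bar\rho\,\mathbf 1_{U_S}\ \text{ if $S$ is active},
\]
where $\bar\rho$ is the mean of $\rho$ over $U_S$. Define
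\[
\bZ_S(x)=\frac1{2\pi}\int\frac{x-y}{|x-y|^2}\,\rho'(y)\,dy .
\]
Then $\bZ_S\in W^{1,2}(B)$, $\dv\bZ_S=\rho'$ and $\curl\bZ_S=0$. The divergence of
$\bY_S-\bZ_S$ vanishes in $S$ and has zero integral over every hole. Hence there is
a single-valued $\xi_S\in W^{2,2}(S)$ with
\begin{equation}\label{decomp}
\bY_S=\bZ_S+\nabla^\perp\xi_S,\qquad \Delta\xi_S=\curl\bA\qquad\text{in }S .
\end{equation}

We claim that
\begin{equation}\label{Z}
|\bZ_S|\le C\sigma^{1/8}Q,\qquad\text{where }\ Q=(\dv\bA)^\#+M\omega^\#+M .
\end{equation}
The function $Q$ does not depend on $S$, and $\|Q\|_4\le CM$ by Lemma~\ref{L3}. For
small $S$ the claim follows at once from that lemma. For active $S$ the lemma
bounds the contribution of $E_S$ by
\[
C\sigma^{9/8}\big((\dv\bA)^\#+M\sigma^{-1}\omega^\#\big).
\]
By the choice of $\theta_S$ we have $\int h_S\rho\,dx=-a_S+\theta_Se_S=0$. In view
of \eqref{hole}, this gives
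\[
\Big|\int_{U_S}\rho\,dx\Big|\le\int_{E_S}|\rho|\,dx\le\sigma^{9/2}\|\rho\|_2 .
\]
So the contribution of $U_S$ is at most
$C|\bar\rho|\,|U_S|^{1/2}\le C\sigma^4\|\rho\|_2\le CM\sigma^3$. This proves
\eqref{Z}.

It follows from \eqref{imb} and \eqref{Z} that the fields $\bZ_S$ contribute at most
$Ce^LM\sigma^{1/8}$ to \eqref{sum}. It also follows that
\begin{equation}\label{gradxi}
|\nabla\xi_S|\le Q'\ \text{ in }S,\qquad
Q'=|\bA|+CM\sigma^{-1}|\bv|+CQ,\qquad \|Q'\|_4\le CM/\sigma .
\end{equation}

\smallskip
5. \emph{Use of the Euler equation.} Let $S\in\mathcal G$, and let $T$ be a
component of $\{x\in S:\ d(\psi(x))>\sigma\delta/2\}$. By \eqref{imb}, the
$r$-neighbourhood of $T$ lies in $S$ for $r=c(\sigma\delta)^2$. Take the closed
squares of a grid of mesh $r/2$ that meet $T$. They lie in $S$, their union is
connected, and there are at most $Cr^{-2}$ of them. By \eqref{gradxi} and Morrey's
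inequality, the oscillation of $\xi_S$ on each square is at most $CM/\sigma$. So
there is a constant $k_T$ such that
\begin{equation}\label{osc}
|\xi_S-k_T|\le CM\sigma^{-1}(\sigma\delta)^{-4}\quad\text{on }T .
\end{equation}

Put $\zeta=\varphi_S\,g(\psi)(\xi_S-k_T)$ on each such $T$, and $\zeta=0$ elsewhere.
Only finitely many $T$ meet the support of $g(\psi)$, and $g(\psi)$ vanishes near
their boundaries. Thus $\zeta\in W^{2,2}$ has compact support in $\Omega$. On $T$,
\[
\Delta\zeta=\varphi_S\big(g\curl\bA+2g'\,\nabla\psi\cdot\nabla\xi_S
+(g'\omega+g''|\bv|^2)(\xi_S-k_T)\big).
\]
From \eqref{imb}, \eqref{gradxi} and \eqref{osc} we get
\[
\|\Delta\zeta\|_2\le Ce^LM\sigma^{-1}(\sigma\delta)^{-6}=Ce^LM\sigma^{-121}.
\]
Since $\bX\cdot\nabla^\perp\psi=0$, the fields $\nabla^\perp\xi_S$ contribute exactly
$\int\bX\cdot\nabla^\perp\zeta\,dx$ to \eqref{sum}. By \eqref{euler},
\[
|I|\le Ce^LM\big(\sigma^{1/8}+\varepsilon\sigma^{-121}\big).
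\]
Together with the estimates at the end of Step 3, this gives \eqref{key}.
\end{proof}

\section{Existence theorem}

In a general domain the boundary datum is prescribed through an extension. Let
\begin{equation}\label{A}
\bA\in W^{1,2}(\Omega)\cap L^4(\Omega),\qquad \dv\bA=0\ \text{ in }\Omega,
\end{equation}
and let $\bff\in H(\Omega)^*$. A \emph{weak solution} of \eqref{NS} is a field $\bu$
such that $\bw=\bu-\bA\in H(\Omega)$ and
\begin{equation}\label{weak}
\nu\int_\Omega\nabla\bu:\nabla\bfeta\,dx-\int_\Omega(\bu\cdot\nabla)\bfeta\cdot\bu\,dx
=\langle\bff,\bfeta\rangle\qquad\forall\,\bfeta\in H(\Omega).
\end{equation}
The condition $\bA\in L^4(\Omega)$ makes the convective term meaningful. It is
automatic if $\bA$ is the restriction of a field in $W^{1,2}(B)$. For a Lipschitz
domain and $\ba\in W^{1/2,2}(\partial\Omega)$, Lemma~\ref{L1} shows that an
extension satisfying \eqref{A} exists exactly when \eqref{flux} holds, and the
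definition is then the usual one.

\begin{theorem}\label{T1}
Let $\Omega\subset\R^2$ be any bounded domain, let $\nu>0$, and let $\bA$ satisfy
\eqref{A}. Then problem \eqref{NS} has a weak solution for every
$\bff\in H(\Omega)^*$. Every weak solution satisfies
\[
\|\bu-\bA\|_H\le c(\Omega,\nu,\bA)\,(1+\|\bff\|_*).
\]
\end{theorem}

\begin{proof}
1. Replacing $\bu,\bA,\bff$ by $\bu/\nu,\bA/\nu,\bff/\nu^2$, we may take $\nu=1$.
Extend $\bA$ in any way to a field in $L^4(B)$. Define
$\cP_{\bA}:H(\Omega)\to H(\Omega)^*$ and $\bG\in H(\Omega)^*$ by
\begin{align*}
\langle\cP_{\bA}\bw,\bfeta\rangle&=\int_\Omega\Big(\nabla\bw:\nabla\bfeta
+\big((\bw+\bA)\cdot\nabla\big)\bw\cdot\bfeta-(\bw\cdot\nabla)\bfeta\cdot\bA\Big)dx,\\
\langle\bG,\bfeta\rangle&=\langle\bff,\bfeta\rangle
+\int_\Omega\Big((\bA\cdot\nabla)\bfeta\cdot\bA-\nabla\bA:\nabla\bfeta\Big)dx .
\end{align*}
The map $\cP_{\bA}$ is continuous, and \eqref{weak} is the equation
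$\cP_{\bA}\bw=\bG$.

\smallskip
2. Suppose that $\bA'\in W^{1,2}(B)$, $M\ge1+\|\bA'\|_{W^{1,2}(B)}$,
$L\ge c_0[\bA']$ and $\sigma\in(0,\frac18]$ satisfy
\begin{equation}\label{choice}
\|\bA-\bA'\|_4+M^2\big(\sigma^{1/8}+\fm(\sigma^{19})^{1/4}\big)\le c_1e^{-2L},
\end{equation}
where the small absolute constant $c_1$ is fixed below. We show that for all
$\bw\in H(\Omega)$
\begin{equation}\label{coercive}
\|\bw\|_H\le K\big(1+\|\cP_{\bA}\bw\|_*\big),\qquad
K=C(1+\|\bA\|_4)M^2e^{2L}\sigma^{-121}.
\end{equation}

By continuity it is enough to consider $\bw\in J_0^\infty(\Omega)$. Put
$J=\|\bw\|_H$. We may assume that $J>K$ and $\|\cP_{\bA}\bw\|_*\le J$, since
otherwise \eqref{coercive} is trivial. Let $\bv=\bw/J$. The definition of
$\cP_{\bA}$ then gives
\[
\varepsilon=\|(\bv\cdot\nabla)\bv\|_*\le C(1+\|\bA\|_4)J^{-1}.
\]
Hence $M^2\varepsilon\sigma^{-121}\le c_1e^{-2L}$, provided the constant in $K$ is
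large enough in terms of $c_1$.

Apply Lemma~\ref{L6} to $\bv$ and $\bA'$, and put $\varphi=e^{-h}$. As
$\bv\cdot\nabla\varphi=0$, the field $\bfeta=\varphi\bv$ belongs to
$J_0^\infty(\Omega)$. It satisfies
\[
\curl\bfeta=\varphi(\omega-\nabla h\cdot\nabla\psi),\qquad
\int(\bv\cdot\nabla)\bv\cdot\bfeta\,dx=0,
\]
and, by \eqref{lamb},
\[
(\bA\cdot\nabla)\bv\cdot\bfeta-(\bv\cdot\nabla)\bfeta\cdot\bA
=\varphi\,\omega\nabla\psi\cdot\bA .
\]
Therefore
\[
J^{-1}\langle\cP_{\bA}\bw,\bfeta\rangle=\int\varphi\,\omega^2dx
+\int\varphi\,\omega\nabla\psi\cdot(\bA'-\nabla h)\,dx
+\int\varphi\,\omega\nabla\psi\cdot(\bA-\bA')\,dx .
\]
The first integral is at least $e^{-L}$. By \eqref{key}, \eqref{imb} and
\eqref{choice}, the other two are bounded in modulus by $Cc_1e^{-L}$. We fix $c_1$
so that the right-hand side is at least $\frac12e^{-L}$. By \eqref{hprop},
$\|\bfeta\|_H=\|\curl\bfeta\|_2\le Ce^LM/\sigma$. Hence
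\[
J\le Ce^{2L}M\sigma^{-1}\|\cP_{\bA}\bw\|_*,
\]
and \eqref{coercive} follows.

\smallskip
3. Condition \eqref{choice} can always be met. First take $L=c_0(1+\|\bA\|_4)$.
Next choose $\bA'\in C_0^\infty(B)$ with
$\|\bA-\bA'\|_4\le\min\{1,\frac12c_1e^{-2L}\}$. Then
$c_0[\bA']\le c_0\|\bA'\|_4\le L$. Put $M=1+\|\bA'\|_{W^{1,2}(B)}$, and finally
choose $\sigma$ small by Lemma~\ref{L5}.

The same $L,M,\sigma$ serve for the pair $\lambda\bA,\lambda\bA'$ whenever
$0\le\lambda\le1$. So \eqref{coercive} holds for all the operators
$\cP_{\lambda\bA}$ with a single constant $K$. The case $\lambda=1$ gives the
estimate stated in the theorem.

\smallskip
4. Identify $H(\Omega)^*$ with $H(\Omega)$ and put
$\mathcal T\bw=\bG+\bw-\cP_{\bA}\bw$. In each convective term the derivative can be
moved to $\bfeta$, and the imbedding $H(\Omega)\subset L^4(B)$ is compact. Hence
$\mathcal T$ is continuous and compact.

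Suppose that $\bw=\lambda\mathcal T\bw$ with $0\le\lambda\le1$. Multiplying by
$\lambda$, we get $\cP_{\lambda\bA}(\lambda\bw)=\lambda^2\bG$. By Step 3,
$\lambda\|\bw\|_H\le K(1+\|\bG\|_*)$. On the other hand, the scalar product of
$\bw=\lambda\mathcal T\bw$ with $\bw$ is
\[
\|\bw\|_H^2=\lambda\langle\bG,\bw\rangle+\lambda\int(\bw\cdot\nabla)\bw\cdot\bA\,dx .
\]
Thus
\[
\|\bw\|_H\le\|\bG\|_*+C\|\bA\|_4\,\lambda\|\bw\|_H
\le\|\bG\|_*+C\|\bA\|_4K(1+\|\bG\|_*).
\]
This bound does not depend on $\lambda$. By the Leray--Schauder theorem,
$\mathcal T$ has a fixed point $\bw$, and $\bu=\bA+\bw$ is a weak solution.
\end{proof}

\begin{remark}
The assumption $\nabla\bA\in L^2(\Omega)$ was used only to define $\bG$. The proof
therefore also applies to boundary data of infinite energy. If $\bA\in L^4(\Omega)$
solves the homogeneous Stokes system in $\Omega$, then \eqref{NS} has a
distributional solution in $\bA+H(\Omega)$.
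\end{remark}

For finitely connected domains all the choices in this proof are explicit.

\begin{theorem}\label{T2}
Let $\overline\Omega\subset B$, and let $\Omega^c$ have $N<\infty$ components. Let
$\bA\in W^{1,2}(B)$ be divergence free in $\Omega$. Then every weak solution of
\eqref{NS} satisfies
\[
\|\nabla\bu\|_{L^2(\Omega)}\le CN^C\Big(1+\frac{\|\bA\|_{W^{1,2}(B)}}\nu\Big)^C
\exp\Big(\frac{C\|\dv\bA\|_2}{\nu}\Big)\Big(\nu+\frac{\|\bff\|_*}{\nu}\Big),
\]
where $C$ is an absolute constant. In particular, \eqref{explicit} holds in every
bounded plane Lipschitz domain under condition \eqref{flux} alone.
\end{theorem}

\begin{proof}
Let $\nu=1$. In Step 2 above take
\[
\bA'=\bA,\qquad M=1+\|\bA\|_{W^{1,2}(B)},\qquad L=c_0[\bA],\qquad
\sigma=c_2(NMe^L)^{-16}.
\]
By Lemma~\ref{L5}, $\fm(\sigma^{19})\le2N\sigma^{19}$. So \eqref{choice} holds if
the absolute constant $c_2$ is small, and then $K\le C(NMe^L)^C$. Since
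$L\le C\|\dv\bA\|_2$ and $\|\bG\|_*\le\|\bff\|_*+CM^2$, the estimate follows from
\eqref{coercive}. For general $\nu$, rescale as in Step 1. To obtain
\eqref{explicit}, take $\bA$ from Lemma~\ref{L1}.
\end{proof}

We have made no attempt to reduce the exponent $C$. We do not know whether the
exponential dependence on the fluxes is necessary.

\section{Three-dimensional flows with slip}

Let now $\Omega\subset\R^3$ be a bounded domain with $C^\infty$ boundary. Norms and
volume integrals refer to $\Omega$. We replace the boundary condition in \eqref{NS}
by Navier's condition
\begin{equation}\label{slip}
\bu\cdot\bn=\ba\cdot\bn,\qquad
\big(2\nu D(\bu)\bn+\beta\bu\big)_\tau=\bb\qquad\text{on }\partial\Omega .
\end{equation}
Here $D(\bu)$ is the symmetric part of $\nabla\bu$, the subscript $\tau$ denotes the
tangential part, and $\beta$ is the friction coefficient. For $\bb=\beta\ba_\tau$,
the no-slip condition is the formal limit of \eqref{slip} as $\beta\to\infty$.

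Let $\cK\bz=(\bz\cdot\nabla)\bn$ be the Weingarten map, a symmetric operator on
tangent vectors. Let $\kappa(x)$ be its largest eigenvalue, so that $\kappa=1/R$
for a ball of radius $R$. Denote by $H_\tau(\Omega)$ the space of divergence free
fields in $W^{1,2}(\Omega)$ with zero normal trace.

If $\ba\in W^{3/2,2}(\partial\Omega)$ satisfies \eqref{flux}, it has a divergence
free extension $\bA\in W^{2,2}(\Omega)\subset L^\infty(\Omega)$ with
$\|\bA\|_{W^{2,2}}\le c_\Omega\|\ba\|_{W^{3/2,2}(\partial\Omega)}$; see \cite{Galdi}.
A \emph{weak solution} of the slip problem is a field $\bu\in\bA+H_\tau(\Omega)$
such that, for all $\bfeta\in H_\tau(\Omega)$,
\begin{equation}\label{weakslip}
2\nu\int D(\bu):D(\bfeta)\,dx+\int_{\partial\Omega}(\beta\bu-\bb)\cdot\bfeta\,dS
+\int(\curl\bu\times\bu)\cdot\bfeta\,dx=\int\bff\cdot\bfeta\,dx .
\end{equation}

The weight is provided by the next lemma. Positive solutions of such Neumann
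problems are known; see \cite{DV}. What we need is that the bounds do not depend on
$\bw$.

\begin{lemma}\label{L7}
Let $\mu>0$ and $\bu=\bA+\bw$, where $\bw\in H_\tau(\Omega)$. There is
$\varphi\in W^{2,2}(\Omega)$ such that $\varphi\bu+\mu\nabla\varphi\in H_\tau(\Omega)$
and
\[
\exp\big(-c_\Omega\|\bA\|_\infty/\mu\big)\le\varphi\le1,\qquad
\mu\|\nabla\varphi\|_2\le\|\bA\|_2 .
\]
\end{lemma}

\begin{proof}
Consider the problem
\begin{equation}\label{adjoint}
\int(\mu\nabla\varphi+\varphi\bu)\cdot\nabla\zeta\,dx=0\qquad
\forall\,\zeta\in W^{1,2}(\Omega).
\end{equation}
Since $\bu\in L^6$ and the imbedding $W^{1,2}\subset L^3$ is compact, it defines a
Fredholm operator of index zero on $W^{1,2}(\Omega)$. Constants solve the adjoint
problem, so there is a solution $\varphi\ne0$. Changing its sign if necessary, we
may assume that $m(k)=|\{\varphi>e^k\}|$ is not identically zero on $\R$.

For $k_1<k_2$ put $\ell=\log\min\{\max\{\varphi,e^{k_1}\},e^{k_2}\}$, and take
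$\zeta=-e^{-\ell}$ in \eqref{adjoint}. As $\bw$ is orthogonal to gradients, we get
\[
\mu\int|\nabla\ell|^2dx=-\int\bu\cdot\nabla\ell\,dx=-\int\bA\cdot\nabla\ell\,dx .
\]
The gradient $\nabla\ell$ vanishes outside a set of measure at most
$m(k_1)-m(k_2)$. Hence $\mu\|\nabla\ell\|_1\le\|\bA\|_\infty(m(k_1)-m(k_2))$. The
coarea formula and the relative isoperimetric inequality now give
\[
\mu\int_{k_1}^{k_2}\min\{m,|\Omega|-m\}^{2/3}dk
\le c_\Omega\|\bA\|_\infty\big(m(k_1)-m(k_2)\big).
\]
Thus $\mu\min\{m,|\Omega|-m\}^{2/3}\le-c_\Omega\|\bA\|_\infty m'$ almost everywhere.
The function $\min\{s,|\Omega|-s\}^{-2/3}$ is integrable on $(0,|\Omega|)$, and $m$
is nonincreasing. It follows that the interval $\{k:\ 0<m(k)<|\Omega|\}$ has length
at most $c_\Omega\|\bA\|_\infty/\mu$.

Since $m\not\equiv0$ and $m(+\infty)=0$, the function $\varphi$ is bounded and
positive, and the oscillation of $\log\varphi$ is at most this length. Normalizing
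by $\operatorname{ess\,sup}\varphi=1$, we obtain the first estimate. The choice
$\zeta=\varphi$ gives
$\mu\|\nabla\varphi\|_2^2=-\int\varphi\bA\cdot\nabla\varphi\,dx$, which implies the
second.

Finally, $\varphi\bu\in L^6$, so the $L^q$ theory of the Neumann problem gives
$\nabla\varphi\in L^6$. Then $\varphi\bu\in W^{1,2}$, and therefore
$\varphi\in W^{2,2}$. Equation \eqref{adjoint} says that
$\varphi\bu+\mu\nabla\varphi$ is divergence free and has zero normal trace.
\end{proof}

\begin{theorem}\label{T3}
Let $\Omega\subset\R^3$ be a smooth bounded domain, and let
$\beta\in C^1(\partial\Omega)$ satisfy $\beta\ge\max\{0,2\nu\kappa\}$. Let
$\bff\in L^2(\Omega)$, let $\bb\in W^{1/2,2}(\partial\Omega)$ be tangential, and let
$\ba\in W^{3/2,2}(\partial\Omega)$ satisfy \eqref{flux}. Then the slip problem has a
weak solution. Every weak solution satisfies
\[
\|\bu\|_{W^{1,2}}\le c\,R\exp\big(c\|\ba\|_{W^{3/2,2}}\big),\qquad
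R=\|\ba\|_{W^{3/2,2}}+\|\bb\|_{W^{1/2,2}}+\|\bff\|_2,
\]
where $c=c(\Omega,\nu,\beta)$.
\end{theorem}

\begin{proof}
1. Let $\bz\in W^{2,2}(\Omega)$ be divergence free and let
$\bfeta\in H_\tau(\Omega)$. Integration by parts gives
\[
2\int D(\bz):D(\bfeta)\,dx=\int\curl\bz\cdot\curl\bfeta\,dx
+2\int_{\partial\Omega}\bn\cdot(\bfeta\cdot\nabla)\bz\,dS .
\]
If $\bz$ is tangential, the last integrand equals $-\cK\bz\cdot\bfeta$. Put
$\cB=\beta-2\nu\cK$. By hypothesis this operator is nonnegative on tangent vectors.
By density of smooth fields, for all $\bw,\bfeta\in H_\tau(\Omega)$,
\begin{align*}
((\bw,\bfeta))&:=2\nu\int D(\bw):D(\bfeta)\,dx
+\int_{\partial\Omega}\beta\bw\cdot\bfeta\,dS\\
&\phantom{:}=\nu\int\curl\bw\cdot\curl\bfeta\,dx
+\int_{\partial\Omega}\cB\bw\cdot\bfeta\,dS .
\end{align*}
Near a boundary point farthest from the origin we have $\kappa>0$, and hence
$\beta>0$. A rigid motion that vanishes on a piece of surface vanishes identically.
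So, by Korn's inequality, $((\cdot,\cdot))$ is a scalar product on $H_\tau(\Omega)$
equivalent to that of $W^{1,2}$.

Write $\bu=\bA+\bw$ and $\bom=\curl\bu$, and put a factor $\lambda\in[0,1]$ in front
of the nonlinear term of \eqref{weakslip}. The resulting identity is
\begin{equation}\label{homotopy}
\int\big(\nu\bom\cdot\curl\bfeta+\lambda(\bom\times\bu)\cdot\bfeta\big)dx
+\int_{\partial\Omega}(\cB\bw+\bg)\cdot\bfeta\,dS=\int\bff\cdot\bfeta\,dx .
\end{equation}
Here $\bg$ is the tangential field defined by
$\bg\cdot\bfeta=2\nu\,\bn\cdot(\bfeta\cdot\nabla)\bA+(\beta\bA-\bb)\cdot\bfeta$, so
that $\|\bg\|_{W^{1/2,2}(\partial\Omega)}\le cR$.

The map $\bw\mapsto\bom\times\bu$ is continuous and bounded from $H_\tau(\Omega)$ to
$L^{3/2}(\Omega)$, and $L^{3/2}(\Omega)$ is compactly imbedded in $H_\tau(\Omega)^*$.
For $\lambda=0$ the problem is linear and uniquely solvable. By the Leray--Schauder
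theorem, it suffices to prove the stated estimate for all solutions of
\eqref{homotopy} with $0<\lambda\le1$.

\smallskip
2. Apply Lemma~\ref{L7} with $\mu=\nu/\lambda$. Then $e^{-L}\le\varphi\le1$, where
$L=c_\Omega\|\bA\|_\infty/\nu$. Take $\bfeta=\varphi\bu+\mu\nabla\varphi$ in
\eqref{homotopy}. Since $\curl\bfeta=\varphi\bom+\nabla\varphi\times\bu$, we have
\[
\nu\bom\cdot\curl\bfeta+\lambda(\bom\times\bu)\cdot\bfeta
=\nu\varphi|\bom|^2+\nu\bom\cdot(\nabla\varphi\times\bu)
+\nu(\bom\times\bu)\cdot\nabla\varphi=\nu\varphi|\bom|^2 .
\]
Therefore
\begin{equation}\label{energy}
\begin{split}
\nu\int\varphi|\bom|^2dx+\int_{\partial\Omega}\varphi\,\cB\bw\cdot\bw\,dS
&=\int\bff\cdot\bfeta\,dx
-\int_{\partial\Omega}\varphi\,(\cB\bw\cdot\bA+\bg\cdot\bu)\,dS\\
&\quad-\mu\int_{\partial\Omega}(\cB\bw+\bg)\cdot\nabla\varphi\,dS .
\end{split}
\end{equation}
Because $\cB\ge0$, the left-hand side is at least
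$e^{-L}\big(\frac12((\bw,\bw))-cR^2\big)$. By Lemma~\ref{L7}, the first two terms on
the right are bounded by $cR(R+\|\bw\|_{W^{1,2}})$.

For the last term, choose $\bE\in W^{1,2}(\Omega)$ with trace
$(\cB\bw+\bg)\times\bn$ and $\|\bE\|_{W^{1,2}}\le c(R+\|\bw\|_{W^{1,2}})$. Then
$\bn\times\bE=\cB\bw+\bg$ on $\partial\Omega$, and so
\[
\mu\Big|\int_{\partial\Omega}(\cB\bw+\bg)\cdot\nabla\varphi\,dS\Big|
=\mu\Big|\int\curl\bE\cdot\nabla\varphi\,dx\Big|\le cR\big(R+\|\bw\|_{W^{1,2}}\big).
\]
Thus \eqref{energy} gives $\|\bw\|_{W^{1,2}}^2\le ce^LR(R+\|\bw\|_{W^{1,2}})$. Hence
$\|\bw\|_{W^{1,2}}\le ce^LR$, uniformly in $\lambda$.
\end{proof}

\begin{remark}
The condition on $\beta$ is the spatial counterpart of the one in \cite{GY}. An
example of M.~Korobkov and X.~Ren, presented there, shows that in the plane the a
priori estimate can fail without it.
\end{remark}

\begin{remark}
The constant in Theorem~\ref{T3} grows with $\beta$, so the theorem does not yield a
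no-slip solution in the limit. The obstacle is the last integral in \eqref{energy}.
Under the no-slip condition it becomes the pairing of the wall stress with the
tangential gradient of $\varphi$, and we cannot control this pairing by the
Dirichlet integral. In the plane, Lemma~\ref{L6} avoids it by means of a weight
that is constant on streamlines. We know no substitute for that construction in a
general three-dimensional domain.
\end{remark}

\end{document}
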